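\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage{hyperref}
\usepackage{fullpage}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{main}{Main Theorem}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{hyp}{Hypothesis}

\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\T}{\mathbf{T}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Iw}{\mathrm{Iw}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\End}{End}
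\DeclareMathOperator{\tr}{tr}

\title{Hilbert modular forms of weight $(p,1)$ and ordinary primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix a real quadratic field $F$ and a level. We prove that for every large prime $p$ inert in $F$, all Hilbert cuspidal eigenforms of weight $(p,1)$ have complex multiplication, unless one of a fixed finite set of non-CM forms of weight $(2,2)$ is non-ordinary at $p$. Under a checkable condition on the Hecke fields of that set, this determines the forms of partial weight one for a positive density of prime weights. The proof attaches to each form a logarithmic differential on the Hilbert modular surface modulo $p$, and takes its residues along the supersingular curves.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background}

Let $F$ be a real quadratic field. When $k_1,k_2\geq 2$, the dimension of a space of Hilbert cusp forms of weight $(k_1,k_2)$ is given by the Riemann--Roch theorem or the trace formula. Neither method applies in \emph{partial weight one}, that is, in weight $(k,1)$ with $k\geq 3$ odd. The corresponding automorphic representations occur in two adjacent degrees of coherent cohomology, and cancel in the Euler characteristic.

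Hecke characters of CM quadratic extensions of $F$ give examples in each such weight. For a long time no others were known. Moy and Specter \cite{MS} then found a non-CM eigenform of weight $(5,1)$ and level $14$ over $\Q(\sqrt5)$. All the other spaces in their search consisted of CM forms. This suggests the following question.

\begin{quote}
At a fixed level, is every eigenform of weight $(k,1)$ a CM form once $k$ is large?
\end{quote}

It is the analogue of the question, studied by Finis, Grunewald and Tirao \cite{FGT}, of whether Bianchi forms of large weight are all lifts. Even the weaker assertion that there are \emph{infinitely many} $k$ with only CM forms appears to be open for a general level.

The available methods go in other directions. The algorithm of \cite{MS} treats one weight at a time. Stubley \cite{Stu} studies classical points of partial weight one in ordinary families. Diamond and Sasaki \cite{DS} relate mod $p$ forms of partial weight one to Serre weights, at a fixed prime $p$. Our goal is to separate CM from non-CM forms in infinitely many weights at once. We do so by letting the residue characteristic grow with the weight.

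\subsection{Main result}

Let $U\subset\GL_2(\widehat{\O}_F)$ be an open subgroup, and put $U^1=U\cap\SL_2(\widehat{\O}_F)$. In Definition \ref{def-Sigma} we attach to $U$ a finite set $\Sigma(U)$ of non-CM cuspidal representations of weight $(2,2)$, each of which has a non-zero $U^1$-fixed vector.

For $\sigma$ of weight $(2,2)$, write the Hecke polynomial at an unramified prime $\mf{q}$ as
\[
X^2-a_{\mf{q}}(\sigma)X+\chi_\sigma(\mf{q})\,\mathrm{N}\mf{q}.
\]
The \emph{adjoint Hecke field} $E_\sigma$ is the number field generated by all the $a_{\mf{q}}(\sigma)^2/\chi_\sigma(\mf{q})$. We call $\sigma$ \emph{ordinary} at an inert prime $p$ if the algebraic integer $a_p(\sigma)$ is prime to $p$.

\begin{main}
For all but finitely many primes $p$ inert in $F$, the number of non-CM cuspidal representations of weight $(p,1)$ and level $U$ is at most
\[
\#\{\sigma\in\Sigma(U):\ \sigma\text{ is not ordinary at }p\}.
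\]
Moreover, outside a set of primes of density zero, this number is $0$ whenever $p$ is inert in $F$ and in $E_\sigma$ for every $\sigma\in\Sigma(U)$.
\end{main}

Here every prime counts as inert in $\Q$. If a single prime is inert in $F$ and in all the $E_\sigma$, then such primes have positive density. In that case there are only CM forms of level $U$ and weight $(k,1)$ for $\gg x/\log x$ values $k\leq x$.

The condition on the $E_\sigma$ always holds when the surface attached to $\Gamma=\SL_2(F)\cap U$ has geometric genus at most $2$ (Corollary \ref{cor-genus}). A precise form of the first assertion is Theorem \ref{thm-transfer}, and the second is Corollary \ref{cor-density}.

\begin{rem}
\leavevmode
\begin{enumerate}
\item We do not answer the question above in full, since we only treat prime weights.

\item If the fields $E_\sigma$ have no inert prime in common with $F$, the Main Theorem only reduces the weaker assertion to the existence of infinitely many inert primes at which all of $\Sigma(U)$ is ordinary. One expects almost all inert primes to have this property, but that is not known. See \cite{Suh} for results on ordinary primes of Hilbert modular forms.

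\item Congruences between forms of partial weight one and forms of regular weight belong to the framework of \cite{DS}. What we exploit is that in weight $(p,1)$ the regular weight and the level can both be taken independent of $p$. The congruence is also realized by an injection of Hecke modules, so that multiplicities can be compared.
\end{enumerate}
\end{rem}

\subsection{Outline}

Section \ref{sec-prelim} recalls the geometry of the Hilbert modular surface $\overline{Y}$ in an inert characteristic $p$. There are two partial Hasse invariants $h_1,h_2$, and their divisors $D_1,D_2$ are unions of projective lines. By work of Bachmat--Goren \cite{BG} and Tian--Xiao \cite{TX16,TX19}, the lines in either divisor are indexed by a finite set $\mc{S}$ which does not depend on $p$. Their incidence matrix is the Hecke operator $T_p$.

The invariant $h_2$ has weight $(p,-1)$. If $f$ has weight $(p,1)$, then $f/h_2$ has weight $(0,2)$, and so it is a differential form up to a twist. In Section \ref{sec-residue} we show that it has logarithmic poles along $D_2$. Its residues define an injection
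\[
\Res:\{\text{mod $p$ forms of weight }(p,1)\}\hookrightarrow\{\text{functions }\mc{S}\to\overline{\F}_p\}.
\]
The residue theorem on the lines of $D_1$ then shows that $T_p$ kills the image.

In Section \ref{sec-transfer} we return to characteristic zero. For large $p$, the target of $\Res$ is a direct sum of simple Hecke modules with distinct eigenvalues. Hence two different representations of weight $(p,1)$ are never congruent. A representation congruent to a CM form is congruent to its own quadratic twist, and therefore has CM itself.

Finally, Section \ref{sec-ordinary} produces ordinary primes by the argument of Katz and Ogus \cite{Ogus}.

\subsection{Further directions}

We expect a similar comparison between the weights $(p-r,1)$ and $(r+2,2)$ for each fixed even $r$. For $r>0$, however, the argument of Section \ref{sec-ordinary} no longer produces ordinary primes. Removing the condition on Hecke fields seems to need either new results on ordinary reduction, or a way to show that the mod $p$ forms in question do not lift to characteristic zero.

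\section{Preliminaries}

\label{sec-prelim}

We fix notation and state the geometric facts that we use. Our reference for geometric Hilbert modular forms is \cite{DS}.

\subsection{Automorphic representations}

Let $\tau_1,\tau_2$ be the real embeddings of $F$, and let $\A_f$ be its ring of finite adeles. All cuspidal representations of $\GL_2(\A_F)$ are normalized to have central character of finite order.

Such a representation $\pi$ has \emph{weight} $(k_1,k_2)$ if its component at $\tau_i$ is the discrete series, or limit of discrete series, of lowest weight $k_i$. It has \emph{level} $U$ if the space $\pi^U$ of $U$-fixed vectors in its finite part is non-zero.

We say that $\pi$ is \emph{CM} if $\pi\cong\pi\otimes\epsilon$ for a totally odd quadratic character $\epsilon$. By \cite{LL}, this means that $\pi$ is induced from a CM quadratic extension of $F$. In weight $(2,2)$, every non-trivial character with $\pi\cong\pi\otimes\epsilon$ is totally odd and quadratic.

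\subsection{An auxiliary level}

Write $U(N)\subset\GL_2(\widehat{\O}_F)$ for the principal congruence subgroup of level $N$. Choose an integer $N_0$ with $U(N_0)\subset U$.

\begin{lem}
\label{lem-eps}
If $\sigma^{U^1}\neq0$ and $\sigma\cong\sigma\otimes\epsilon$, then $\epsilon$ is unramified at every finite place $v\nmid N_0$.
\end{lem}

\begin{proof}
The group $\GL_2(\O_{F,v})$ acts on the $\SL_2(\O_{F,v})$-fixed vectors of $\sigma_v$ through the determinant. So some twist of $\sigma_v$ is unramified. That twist is also invariant under $\otimes\epsilon_v$, which forces $\epsilon_v$ to be unramified.
\end{proof}

Now fix a multiple $N$ of $N_0$, and put $V=U(N)$. We take $N$ so divisible that:
\begin{enumerate}[label=(N\arabic*)]
\item $V$ is neat, and sufficiently small for the constructions of \cite{DS,TX16};
\item every quadratic character of $F$ unramified at the finite places prime to $N_0$ is trivial on $\det V$;
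\item every unit of $\O_F$ congruent to $1$ modulo $N$ is the square of a totally positive unit.
\end{enumerate}
Condition (N2) involves finitely many characters. Condition (N3) can be arranged by Chevalley's theorem \cite{Che} that every subgroup of finite index in $\O_F^\times$ contains a congruence subgroup.

\begin{defn}
\label{def-Sigma}
$\Sigma(U)$ is the set of non-CM cuspidal representations $\sigma$ of weight $(2,2)$ and level $V$ such that $\sigma^{U^1}\neq0$.
\end{defn}

This set is finite and stable under Galois conjugation.

\subsection{Quaternionic forms}

Let $B$ be the quaternion algebra over $F$ ramified exactly at $\tau_1$ and $\tau_2$. Identify $(B\otimes_F\A_f)^\times$ with $\GL_2(\A_f)$, and set
\[
\mc{S}=B^\times\backslash\GL_2(\A_f)/V.
\]
For a ring $R$, let $M(R)$ be the module of functions $\mc{S}\to R$. It has an action of the double cosets $[VgV]$.

By the Jacquet--Langlands correspondence and strong multiplicity one,
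\begin{equation}
\label{eq-JL}
M(\C)=\bigoplus_\sigma\sigma^V.
\end{equation}
Here $\sigma$ runs over the cuspidal representations of weight $(2,2)$ and level $V$, together with finitely many characters $\xi\circ\det$ of finite order. Each summand is an absolutely simple module for the Hecke operators at $N$. Different summands have different systems of eigenvalues away from $N$.

For a prime $\mf{q}\nmid N$, the operator $T_{\mf{q}}$ acts by $a_{\mf{q}}(\sigma)$ on a cuspidal summand. It acts by $(1+\mathrm{N}\mf{q})\xi(\mf{q})$ on $\xi\circ\det$.

\subsection{Geometric modular forms}

From now until the end of Section \ref{sec-transfer}, we assume:

\begin{hyp}
$p\geq5$ is a prime which is inert in $F$ and does not divide $N$.
\end{hyp}

Fix an isomorphism $\iota:\C\cong\overline{\Q}_p$, and write $\F=\overline{\F}_p$. The reductions $\overline{\tau}_i:\O_F\to\F$ satisfy $\overline{\tau}_2=\overline{\tau}_1^{\,p}$. Let $\mc{H}$ be the ring spanned by the $[VgV]$ with $g_p=1$. Let $\T\subset\mc{H}$ be the commutative subring spanned by those with $g_v=1$ for all $v\mid Np$.

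Let $Y$ be the smooth integral model at $p$ of the Hilbert modular surface of level $V$, and let $\overline{Y}$ be its fibre over $\F$. For $k,l\in\Z^2$ there are automorphic line bundles
\[
\mc{A}_{k,l}=\omega_1^{k_1}\otimes\omega_2^{k_2}\otimes\delta_1^{l_1}\otimes\delta_2^{l_2}.
\]
Here $\omega_i$ is the $\tau_i$-part of the Hodge bundle, and $\delta_i$ is the determinant of the $\tau_i$-part of de Rham cohomology. The bundle $\mc{A}_{k,l}$ is defined over any base in which $\prod_i\tau_i(\mu)^{k_i+2l_i}=1$ for all $\mu\in\O_F^\times\cap V$. By (N3), this holds for every bundle used below.

We need the following standard facts \cite{DS}.

\begin{enumerate}[label=(G\arabic*)]
\item The bundle
\[
\mc{L}=\mc{A}_{(p,1),\,((1-p)/2,\,0)}
\]
is defined in characteristic zero. For a sufficiently large $p$-adic ring of integers $\O$, the module $H^0(Y_\O,\mc{L})$ is finite free and $\mc{H}$-stable. After extending scalars to $\overline{\Q}_p$, its cuspidal part is $\bigoplus_\pi\pi^V$, the sum being over $\pi$ of weight $(p,1)$.

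\item The Kodaira--Spencer map is an isomorphism
\[
\mc{A}_{(2,0),(-1,0)}\oplus\mc{A}_{(0,2),(0,-1)}\cong\Omega^1_{\overline{Y}}.
\]

\item There are partial Hasse invariants $h_1\in H^0(\overline{Y},\mc{A}_{(-1,p),0})$ and $h_2\in H^0(\overline{Y},\mc{A}_{(p,-1),0})$.

\item Suppose that $\prod_i\overline{\tau}_i(\mu)^{l_i}=1$ for all totally positive units $\mu\in\det V$. Then $\mc{A}_{0,l}$ has a nowhere vanishing section on $\overline{Y}$ on which the prime-to-$p$ part of $\GL_2(\A_f)$ acts through a character of the determinant.
\end{enumerate}

The objects in (G2) and (G3) are compatible with prime-to-$p$ Hecke correspondences. The section in (G4) is the one used in \cite{DS} to twist mod $p$ forms. It comes from extending $u\mapsto\prod_i\overline{\tau}_i(u_p)^{l_i}$ from $\det V$ to a character of $F_+^\times\backslash\A_f^\times$.

Normalizations of the Hecke action differ by powers of $|\det|$, and (G1) is to be read up to such a power. This has no effect on what follows.

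\subsection{The supersingular locus}

Let $D_i\subset\overline{Y}$ be the divisor of $h_i$, and let $\Iw\subset V$ be the subgroup of elements that are upper triangular modulo $p$.

\begin{thm}[Bachmat--Goren, Tian--Xiao \cite{BG,TX16,TX19}]
\label{thm-ss}
\leavevmode
\begin{enumerate}
\item Each $D_i$ is reduced, is a disjoint union of projective lines, and meets every connected component of $\overline{Y}$. The divisors $D_1$ and $D_2$ meet transversally.

\item The bundle $\mc{A}_{k,l}$ has degree $pk_1-k_2$ on each line of $D_1$, and degree $pk_2-k_1$ on each line of $D_2$.

\item There are bijections
\[
\pi_0(D_1)\cong\mc{S},\qquad\pi_0(D_2)\cong\mc{S},\qquad D_1\cap D_2\cong B^\times\backslash\GL_2(\A_f)/\Iw,
\]
compatible with prime-to-$p$ Hecke correspondences. They identify the incidence correspondence $\pi_0(D_2)\leftarrow D_1\cap D_2\to\pi_0(D_1)$ with $T_p$, up to translation by a central element.
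\end{enumerate}
\end{thm}

\section{The residue map}

\label{sec-residue}

In this section we embed $H^0(\overline{Y},\mc{L})$ in the kernel of $T_p$ on $M(\F)$.

\subsection{From modular forms to differentials}

Put $\mc{N}=\mc{A}_{(0,2),(0,-1)}$, viewed as a direct summand of $\Omega^1_{\overline{Y}}$ by (G2).

The exponent $l=((p-1)/2,-1)$ satisfies the condition of (G4). Indeed, by (N3) a unit $\mu\in\det V$ is of the form $\nu^2$ with $\mathrm{N}_{F/\Q}(\nu)=1$, and so
\[
\overline{\tau}_1(\mu)^{(p-1)/2}\,\overline{\tau}_2(\mu)^{-1}
=\overline{\tau}_1(\mu)^{-(p+1)/2}
=\overline{\tau}_1(\nu)^{-(p+1)}=1.
\]
Let $e$ be a section of $\mc{A}_{0,l}$ as in (G4). Comparing weights, we get an isomorphism
\begin{equation}
\label{eq-diff}
H^0(\overline{Y},\mc{L})\overset{\sim}{\to}H^0(\overline{Y},\mc{N}(D_2)),\qquad f\mapsto\alpha_f=\frac{ef}{h_2}.
\end{equation}
Thus $\alpha_f$ is a rational $1$-form with at most simple poles along $D_2$.

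\begin{lem}
\label{lem-log}
The form $\alpha_f$ has logarithmic poles along $D_2$. Its residue along each line $C\subset D_2$ is a constant. This constant is zero only if $f$ vanishes on $C$.
\end{lem}

\begin{proof}
By Theorem \ref{thm-ss}(2), the bundle $\mc{N}|_C$ has degree $2p$, whereas $\Omega^1_C$ has degree $-2$. So the restriction map $\mc{N}|_C\to\Omega^1_C$ is zero.

Choose local coordinates $(t,u)$ with $C=\{t=0\}$. A local generator of $\mc{N}$ then has the form $a\,dt+tb\,du$ with $a,b$ regular. The function $a$ is a unit along $C$, because $\mc{N}$ is a direct summand of $\Omega^1_{\overline{Y}}$. Therefore
\begin{equation}
\label{eq-local}
\alpha_f=\phi\cdot\left(a\,\frac{dt}{t}+b\,du\right),
\end{equation}
where $\phi$ is the expression of $f$ in a local trivialization of $\mc{L}$.

This is a logarithmic form, with residue $(\phi a)|_C$. The residue is a regular function on the projective line $C$, and hence a constant. It vanishes only if $\phi|_C=0$.
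\end{proof}

\begin{defn}
For $f\in H^0(\overline{Y},\mc{L})$, let $\Res(f)\in M(\F)$ be the function on $\mc{S}\cong\pi_0(D_2)$ whose value at $C$ is the residue of $\alpha_f$ along $C$.
\end{defn}

\begin{lem}
\label{lem-equiv}
There is an $\F^\times$-valued character $\eta$ of the prime-to-$p$ finite ideles, trivial on the prime-to-$p$ part of $\det V$, such that
\[
\Res([VgV]f)=\eta(\det g)\,[VgV]\Res(f)
\]
for all $[VgV]\in\mc{H}$.
\end{lem}

\begin{proof}
By (G2)--(G4), the isomorphism (\ref{eq-diff}) is equivariant up to such a character. A prime-to-$p$ Hecke correspondence is finite \'etale and respects $D_2$. Residues commute with pull-back and trace along finite \'etale maps. The lemma now follows from Theorem \ref{thm-ss}(3).
\end{proof}

\subsection{Injectivity}

The next lemma is a case of the argument of Diamond and Kassaei \cite{DK} on minimal weights.

\begin{lem}
\label{lem-vanish}
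$H^0(\overline{Y},\mc{N})=0$.
\end{lem}

\begin{proof}
Suppose that $s$ is a non-zero section. Both $D_1$ and $D_2$ meet every component of $\overline{Y}$, so we can write $s=h_1^ah_2^bs'$ with $a+b$ maximal. Let $(k_1,k_2)$ be the weight of $s'$.

The divisors $D_i$ are reduced, so $s'$ does not vanish identically on either of them. By Theorem \ref{thm-ss}(2),
\[
pk_1\geq k_2\quad\text{and}\quad pk_2\geq k_1.
\]
Adding these inequalities gives $k_1+k_2\geq0$. On the other hand $k_1+k_2=2-(a+b)(p-1)$. As $p\geq5$, we must have $a=b=0$. But then $(k_1,k_2)=(0,2)$, which violates the first inequality.
\end{proof}

\begin{prop}
\label{prop-inj}
The map $\Res$ is injective.
\end{prop}

\begin{proof}
If $\Res(f)=0$, then $f$ vanishes on $D_2$ by Lemma \ref{lem-log}. So $\alpha_f$ is a regular section of $\mc{N}$, and it is zero by Lemma \ref{lem-vanish}.
\end{proof}

\subsection{The Hecke relation at \texorpdfstring{$p$}{p}}

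\begin{prop}
\label{prop-Tp}
For every $f\in H^0(\overline{Y},\mc{L})$, we have $T_p\Res(f)=0$.
\end{prop}

\begin{proof}
Let $C'$ be a line of $D_1$. The pull-back of $\alpha_f$ to $C'$ is a rational differential, regular away from $C'\cap D_2$.

Let $x\in C'\cap D_2$, and let $C_x$ be the line of $D_2$ through $x$. By transversality, the coordinate $t$ in (\ref{eq-local}) restricts to a uniformizer of $C'$ at $x$. So the pull-back has residue $\Res(f)(C_x)$ at $x$. The residue theorem on $C'$ gives
\[
\sum_{x\in C'\cap D_2}\Res(f)(C_x)=0.
\]
By Theorem \ref{thm-ss}(3), as $C'$ varies these sums are exactly the values of $T_p\Res(f)$.
\end{proof}

\section{Transfer to weight \texorpdfstring{$(2,2)$}{(2,2)}}

\label{sec-transfer}

So far $p$ has been arbitrary, subject to our hypothesis. We now use that $\mc{S}$ does not depend on $p$.

\subsection{The quaternionic module for large \texorpdfstring{$p$}{p}}

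\begin{lem}
\label{lem-large}
For all but finitely many $p$, and every $\iota$, the decomposition \textup{(\ref{eq-JL})} reduces to a decomposition
\[
M(\F)=\bigoplus_\sigma\overline{\sigma}.
\]
Each $\overline{\sigma}$ is a simple $\mc{H}\otimes\F$-module on which $\T$ acts by scalars. Different $\sigma$ give different characters $\T\to\F$.
\end{lem}

\begin{proof}
Choose a number field $E\subset\C$ over which (\ref{eq-JL}) is defined, and a basis of $M(E)$ adapted to it. By Burnside's theorem, there are finitely many Hecke operators at $N$ whose images span $\End(\sigma^V)$ for each $\sigma$. There are also finitely many spherical operators whose eigenvalues separate the $\sigma$.

Now discard the primes $p$ which divide the support of one of these operators. Discard also those at which the basis, the spanning property or the separation degenerates. Only finitely many primes are lost, and the lemma holds for the others.
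\end{proof}

Call $p$ \emph{large} if it satisfies our hypothesis and Lemma \ref{lem-large}, and does not divide the order of $\GL_2(\O_F/N)$.

\subsection{The transfer}

\begin{thm}
\label{thm-transfer}
Let $p$ be large. There is an injection $\pi\mapsto\sigma(\pi)$ from the cuspidal representations of weight $(p,1)$ and level $V$ to those of weight $(2,2)$ and level $V$, with the following properties.
\begin{enumerate}
\item $\dim\pi^V=\dim\sigma(\pi)^V$.
\item $\iota(a_p(\sigma(\pi)))$ is not a $p$-adic unit.
\item If $\pi$ has level $U$ and is not CM, then $\sigma(\pi)\in\Sigma(U)$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $M'$ be $M(\F)$ with the action of each $[VgV]$ multiplied by $\eta(\det g)$. This is a twist by an automorphism of $\mc{H}\otimes\F$, so Lemma \ref{lem-large} holds for $M'$ as well. By Lemma \ref{lem-equiv} and Proposition \ref{prop-inj}, the map $\Res$ is an injection of $\mc{H}$-modules into $M'$.

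Take $\O$ so large that every $\pi^V$ of weight $(p,1)$ is defined over its fraction field. For a sum $W$ of such spaces, put
\[
L_W=W\cap H^0(Y_\O,\mc{L}),\qquad\overline{L}_W=L_W\otimes_\O\F.
\]
The lattice $L_W$ is saturated, and $Y$ is flat. So $\overline{L}_W$ injects into $H^0(\overline{Y},\mc{L})$. We obtain an injection
\begin{equation}
\label{eq-embed}
\Res:\overline{L}_W\hookrightarrow M',\qquad\dim_\F\overline{L}_W=\dim W.
\end{equation}

\emph{Definition of $\sigma(\pi)$.} Take $W=\pi^V$. Then $\T$ acts on $\overline{L}_W$ by a character $\overline{\lambda}_\pi$. By Lemma \ref{lem-large}, the image of (\ref{eq-embed}) lies in a single summand $\overline{\sigma}$. Since that summand is simple, the image is all of it. Define $\sigma(\pi)=\sigma$. This gives (1).

By Proposition \ref{prop-Tp}, the operator $T_p$ kills $\overline{\sigma}$. On $\xi\circ\det$ it acts by the unit $(1+p^2)\xi(p)$. So $\sigma$ is cuspidal, and (2) holds.

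\emph{Injectivity.} Suppose that $\pi\neq\pi'$ but $\overline{\lambda}_\pi=\overline{\lambda}_{\pi'}$, and take $W=\pi^V\oplus\pi'^V$. The only character of $\T$ occurring in $\overline{L}_W$ is $\overline{\lambda}_\pi$. So (\ref{eq-embed}) again lands in $\overline{\sigma}$. This is impossible, since $\dim W>\dim\pi^V=\dim\overline{\sigma}$. Hence
\begin{equation}
\label{eq-nocong}
\overline{\lambda}_\pi=\overline{\lambda}_{\pi'}\ \Longrightarrow\ \pi=\pi'.
\end{equation}
As $\sigma(\pi)$ determines $\overline{\lambda}_\pi$, the map $\pi\mapsto\sigma(\pi)$ is injective.

\emph{Proof of \textup{(3)}.} Let $\pi$ have level $U$. The finite group $\Delta=U^1V/V$ has order prime to $p$, and it acts through elements of $\mc{H}$ of determinant $1$. So the isomorphism $\overline{L}_{\pi^V}\cong\overline{\sigma}$ is $\Delta$-equivariant for the untwisted actions. Taking $\Delta$-invariants commutes with reduction modulo $p$. Since $\pi^V$ has a non-zero $\Delta$-fixed vector, so does $\sigma^V$. Thus $\sigma^{U^1}\neq0$.

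It remains to show that $\pi$ is CM whenever $\sigma$ is. Suppose that $\sigma\cong\sigma\otimes\epsilon$ with $\epsilon$ totally odd and quadratic. By Lemma \ref{lem-eps} and (N2), the character $\epsilon$ is trivial on $\det V$. So $\pi\otimes\epsilon$ also has weight $(p,1)$ and level $V$.

If $[VgV]\in\T$ and $\epsilon(\det g)=-1$, then $[VgV]$ acts as zero on $\sigma^V$. Therefore $\overline{\lambda}_\pi([VgV])=0$ for all such $g$. This says that $\overline{\lambda}_{\pi\otimes\epsilon}=\overline{\lambda}_\pi$. By (\ref{eq-nocong}) we get $\pi\otimes\epsilon\cong\pi$, as required.
\end{proof}

Parts (2) and (3), together with injectivity, prove the first assertion of the Main Theorem.

\section{Ordinary primes and applications}

\label{sec-ordinary}

\subsection{Ordinary primes inert in \texorpdfstring{$F$}{F}}

Inert primes have density zero among the primes of $F$. We therefore apply the Chebotarev theorem over $\Q$. All densities below are densities of rational primes.

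Fix a non-CM representation $\sigma$ of weight $(2,2)$. For an inert prime $p$ at which it is unramified, put
\[
b_p=a_p(\sigma)^2/\chi_\sigma(p)\in\O_{E_\sigma}.
\]
We use two known results.
\begin{itemize}
\item For an auxiliary prime $\ell$, there is a Galois representation $\rho:G_F\to\GL_2(\overline{\Q}_\ell)$ attached to $\sigma$ \cite{Tay}. Since $\sigma$ is not CM, the projective image of $\rho$ is Zariski dense in $\PGL_2$; see \cite{Dim}.
\item The Ramanujan bound holds for $\sigma$ and its conjugates \cite{Bla}. So every conjugate of $b_p$ has absolute value at most $4p^2$.
\end{itemize}

\begin{lem}
\label{lem-cheb}
For every algebraic number $t$, the set of inert primes with $b_p=tp^2$ has density zero.
\end{lem}

\begin{proof}
Let $r:G_F\to\PGL_2(\overline{\Q}_\ell)$ be the projectivization of $\rho$, and fix $c\in G_\Q\smallsetminus G_F$. Let $H\subset\PGL_2\times\PGL_2$ be the Zariski closure of the image of
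\[
g\mapsto(r(c^{-1}gc),r(g)),\qquad g\in G_F.
\]
It surjects onto both factors. By Goursat's lemma, $H$ is either the whole product or a graph $\{(AyA^{-1},y)\}$ with $A\in\PGL_2$. In both cases $H$ is connected.

An inert prime $p$ has a Frobenius element of the form $cg$ with $g\in G_F$. Then $(cg)^2=c^2\cdot c^{-1}gc\cdot g$ is a Frobenius element for the prime $p\O_F$. So $b_p/p^2$ is the value, at the image of $g$, of the regular function
\[
\Phi(x,y)=\frac{\tr^2}{\det}\big(r(c^2)\,x\,y\big)
\]
on $H$.

This function is not constant. That is clear if $H$ is the whole product. If $H$ is a graph, put $z=A^{-1}y$. Then $r(c^2)xy=r(c^2)A^2z^2$, and the squaring map on $\PGL_2$ is dominant.

Hence $\{\Phi=t\}$ is a proper closed subvariety of the connected group $H$. It meets the compact, Zariski dense image of $G_F$ in a closed set of Haar measure zero. The lemma follows from the Chebotarev theorem for $\ell$-adic Lie extensions \cite{Ser}.
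\end{proof}

\begin{prop}
\label{prop-ord}
The set of primes $p$ which are inert in both $F$ and $E_\sigma$, and at which $\sigma$ is not ordinary, has density zero.
\end{prop}

\begin{proof}
We may discard the primes which ramify in the field $E'$ generated by all the $a_{\mf{q}}(\sigma)$ and $\chi_\sigma(\mf{q})$. If $\sigma$ is not ordinary at $p$, then $a_p(\sigma)$ lies in some prime $\lambda\mid p$ of $E'$, and so $b_p\in\lambda^2$.

Since $p$ is inert in $E_\sigma$ and unramified in $E'$, it follows that $b_p\in p^2\O_{E_\sigma}$. Thus $b_p/p^2$ is an integer of $E_\sigma$ whose conjugates all have absolute value at most $4$. There are finitely many such integers, and Lemma \ref{lem-cheb} applies to each.
\end{proof}

\subsection{Weights with only CM forms}

\begin{cor}
\label{cor-density}
Let $\mc{P}$ be the set of primes inert in $F$ and in $E_\sigma$ for every $\sigma\in\Sigma(U)$. For all $p\in\mc{P}$ outside a set of density zero, every cuspidal representation of weight $(p,1)$ and level $U$ is CM. If $\mc{P}$ is non-empty, then it has positive density.
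\end{cor}

\begin{proof}
The first assertion follows from Theorem \ref{thm-transfer} and Proposition \ref{prop-ord}, because $\Sigma(U)$ is finite.

A prime of $\mc{P}$ is unramified in the Galois closure of the compositum of $F$ and the $E_\sigma$. Every prime with the same Frobenius class there also lies in $\mc{P}$. This gives the second assertion.
\end{proof}

This completes the proof of the Main Theorem. We finish with a case in which no Hecke field has to be computed. Put $\Gamma=\SL_2(F)\cap U$. Let $p_g(\Gamma)$ be the dimension of the space of holomorphic cusp forms of weight $(2,2)$ for $\Gamma$. It is the geometric genus of the corresponding Hilbert modular surface.

\begin{cor}
\label{cor-genus}
Every cuspidal representation of weight $(p,1)$ and level $U$ is CM
\begin{enumerate}
\item for all but finitely many inert primes $p$, if $p_g(\Gamma)=0$;
\item for all inert primes $p$ outside a set of density zero, if $p_g(\Gamma)=1$;
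\item for a set of primes $p$ of positive density, if $p_g(\Gamma)=2$.
\end{enumerate}
\end{cor}

\begin{proof}
A representation $\sigma\in\Sigma(U)$ has no non-trivial self-twist. By \cite{LL}, every irreducible constituent of its restriction to $\SL_2(\A_F)$ is therefore cuspidal automorphic. One of these constituents is holomorphic at both real places and has a $U^1$-fixed vector. It gives an eigenform of weight $(2,2)$ for $\Gamma$, whose Hecke eigenvalues determine the numbers $a_{\mf{q}}(\sigma)^2/\chi_\sigma(\mf{q})$.

So at most $p_g(\Gamma)$ different systems of these numbers arise from $\Sigma(U)$. The set of systems is Galois stable, and the orbit of the system of $\sigma$ has $[E_\sigma:\Q]$ elements.

If $p_g(\Gamma)=0$, then $\Sigma(U)$ is empty, and Theorem \ref{thm-transfer} gives (1). If $p_g(\Gamma)=1$, then every $E_\sigma$ is $\Q$. If $p_g(\Gamma)=2$, then either every $E_\sigma$ is $\Q$ or they all equal one quadratic field. Any two quadratic fields have a common inert prime. So (2) and (3) follow from Corollary \ref{cor-density}.
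\end{proof}

\begin{rem}
Suppose that $U\supset\SL_2(\widehat{\O}_F)$, so that $\Gamma=\SL_2(\O_F)$. By the classification of Hirzebruch and Zagier \cite{HZ}, the surface is rational when $F$ has discriminant $5$, $8$, $12$, $13$, $17$, $21$, $24$, $28$, $33$ or $60$. Case (1) applies to these fields. The surface is a blown-up K3 surface when the discriminant is $29$, $37$, $40$, $41$, $44$, $56$, $57$, $69$ or $105$. Case (2) applies to these.
\end{rem}

\begin{thebibliography}{FGT10}

\bibitem[BG99]{BG}
E.~Bachmat and E.~Z. Goren.
\newblock On the non ordinary locus in Hilbert--Blumenthal surfaces.
\newblock {\em Math. Ann.}, 313, 1999.

\bibitem[Bla06]{Bla}
D.~Blasius.
\newblock Hilbert modular forms and the Ramanujan conjecture.
\newblock In {\em Noncommutative geometry and number theory}, Aspects Math. E37. Vieweg, 2006.

\bibitem[Che51]{Che}
C.~Chevalley.
\newblock Deux th\'eor\`emes d'arithm\'etique.
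\newblock {\em J. Math. Soc. Japan}, 3, 1951.

\bibitem[Dim05]{Dim}
M.~Dimitrov.
\newblock Galois representations modulo $p$ and cohomology of Hilbert modular varieties.
\newblock {\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 38, 2005.

\bibitem[DK17]{DK}
F.~Diamond and P.~L. Kassaei.
\newblock Minimal weights of Hilbert modular forms in characteristic $p$.
\newblock {\em Compos. Math.}, 153, 2017.

\bibitem[DS23]{DS}
F.~Diamond and S.~Sasaki.
\newblock A Serre weight conjecture for geometric Hilbert modular forms in characteristic $p$.
\newblock {\em J. Eur. Math. Soc.}, 25, 2023.

\bibitem[FGT10]{FGT}
T.~Finis, F.~Grunewald, and P.~Tirao.
\newblock The cohomology of lattices in $\SL(2,\C)$.
\newblock {\em Experiment. Math.}, 19, 2010.

\bibitem[HZ77]{HZ}
F.~Hirzebruch and D.~Zagier.
\newblock Classification of Hilbert modular surfaces.
\newblock In {\em Complex analysis and algebraic geometry}. Iwanami Shoten, 1977.

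\bibitem[LL79]{LL}
J.-P. Labesse and R.~P. Langlands.
\newblock $L$-indistinguishability for $\SL(2)$.
\newblock {\em Canad. J. Math.}, 31, 1979.

\bibitem[MS15]{MS}
R.~A. Moy and J.~Specter.
\newblock There exist non-CM Hilbert modular forms of partial weight 1.
\newblock {\em Int. Math. Res. Not.}, 2015.

\bibitem[Ogu82]{Ogus}
A.~Ogus.
\newblock Hodge cycles and crystalline cohomology.
\newblock In {\em Hodge cycles, motives, and Shimura varieties}, Lecture Notes in Math. 900. Springer, 1982.

\bibitem[Ser81]{Ser}
J.-P. Serre.
\newblock Quelques applications du th\'eor\`eme de densit\'e de Chebotarev.
\newblock {\em Publ. Math. IH\'ES}, 54, 1981.

\bibitem[Stu23]{Stu}
E.~Stubley.
\newblock Classical forms of weight one in ordinary families.
\newblock {\em J. Th\'eor. Nombres Bordeaux}, 35, 2023.

\bibitem[Suh20]{Suh}
J.~Suh.
\newblock Ordinary primes in Hilbert modular varieties.
\newblock {\em Compos. Math.}, 156, 2020.

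\bibitem[Tay89]{Tay}
R.~Taylor.
\newblock On Galois representations associated to Hilbert modular forms.
\newblock {\em Invent. Math.}, 98, 1989.

\bibitem[TX16]{TX16}
Y.~Tian and L.~Xiao.
\newblock On Goren--Oort stratification for quaternionic Shimura varieties.
\newblock {\em Compos. Math.}, 152, 2016.

\bibitem[TX19]{TX19}
Y.~Tian and L.~Xiao.
\newblock Tate cycles on some quaternionic Shimura varieties mod $p$.
\newblock {\em Duke Math. J.}, 168, 2019.

\end{thebibliography}

\end{document}
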